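\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HS}{\mathsf{S}}

\begin{document}
\title[Derivation of the GP Equation for All Time at Positive Density]{On the
Rigorous Derivation of the 3D Gross--Pitaevskii Equation for All Time at
Positive Density: Expanding Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ trapped bosons in $\R^3$ with a short range repulsive interaction,
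hard spheres included. For a class of solutions of the Gross--Pitaevskii
equation with convex phase, we prove that the gas stays locally condensed in the
solution. The error tends to zero with the gas parameter, uniformly in both time
and $N$, although the solutions do not decay. For stationary flows of infinite
mass we take the thermodynamic limit first, the infinite time average second,
and the dilute limit last, and we still obtain the Gross--Pitaevskii state. The
main tool is a sharp lower bound on the many-body stress tensor which holds
modulo a time derivative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gross--Pitaevskii (GP) equation
\begin{equation}
i\partial_t\phi=-\tfrac12\triangle\phi+U(t,x)\phi+|\phi|^2\phi
\quad\text{in }\R^{3+1}
\label{eq:GP}
\end{equation}
is the accepted description of a dilute Bose--Einstein condensate in a trap $U$.
Physicists apply it to clouds which are much longer than the healing length.
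They also apply it to flows which they model as steady, such as a guided atom
laser \cite{Guerin} or a condensate accelerated over a potential step
\cite{Lahav}. A steady flow needs an unlimited supply of particles and an
unlimited amount of time, at a density which is small but fixed. The purpose of
this paper is to derive equation \eqref{eq:GP} in this regime.

The microscopic model is the $N$-body Schr\"odinger equation
\begin{equation}
i\partial_t\psi=\sum_{j=1}^N\Big(-\tfrac12\triangle_{x_j}+U(t,x_j)\Big)\psi
+\sum_{i<j}V(x_i-x_j)\psi
\label{eq:N}
\end{equation}
for a normalized symmetric function $\psi(t)\in L^2(\R^{3N})$. The scattering
length $\alpha$ of $V$ is defined by
\begin{equation}
4\pi\alpha=\inf\Big\{\int_{\R^3}|\nabla f|^2+V|f|^2:\ f\to1\text{ at infinity}\Big\}.
\label{eq:alpha}
\end{equation}
Fix $K\geqslant1$. We call $V:\R^3\to[0,\infty]$ \emph{admissible} if it is a
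nonincreasing function of $|x|$, if $\alpha>0$, and if $V(x)=0$ for $|x|>K\alpha$.
Hard spheres of diameter $\alpha$ are admissible. We put
\[
n=\frac1{4\pi\alpha},\qquad m=\int|\phi|^2dx .
\]
The expected particle density is $n|\phi|^2$, so that $N\approx nm$. There are
thus two independent parameters. The first is the gas parameter
$n\alpha^3=\alpha^2/4\pi$. The second is the size $m$ of the cloud. The usual GP
limit, with interaction $N^2V_1(Nx)$, is $\alpha\to0$ with $m$ fixed. The
thermodynamic limit is $m\to\infty$ with $\alpha$ fixed.

As in X. Chen \cite{Chen}, we divide an experiment into two steps.

\begin{itemize}
\item[Step A.] The gas is cooled to its ground state in a trap $U_0$.

\begin{problem}\label{P1}
Show that a state of nearly minimal energy is a condensate.
\end{problem}

\item[Step B.] The gas is set in motion by imprinting a phase, and the trap is
switched to $U$.

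\begin{problem}\label{P2}
Show that the gas remains a condensate which obeys equation \eqref{eq:GP}, with
an error that is small when $\alpha$ is small, however large $N$ and $t$ are.
\end{problem}
\end{itemize}

In a large cloud we test condensation locally. Let
\[
\gamma(t,x;x')=N\int\psi(t,x,\mathbf{x}_{N-1})\overline{\psi}(t,x',\mathbf{x}_{N-1})\,d\mathbf{x}_{N-1}
\]
be the one-particle density matrix, and let $\Lambda_R(z)$ be the cube with
center $z$ and side $R$. We measure the error by the trace norm
\[
d_R(t,z)=\Tr\Big|\one_{\Lambda_R(z)}\Big(\frac{\gamma(t)}n-|\phi(t)\rangle\langle\phi(t)|\Big)\one_{\Lambda_R(z)}\Big| .
\]

One should not expect a positive answer to Problem \ref{P2} for every $\phi$. At
fixed $\alpha$ the gas is believed to produce excitations at a positive rate, and
an oscillating cloud is believed to thermalize in the end. We solve Problem
\ref{P2} for the following class of solutions.

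\begin{definition}\label{def:exp}
Let $\phi=\sqrt\rho\,e^{iS}$ solve equation \eqref{eq:GP} for $t\geqslant0$, and
let all derivatives of $\log\rho$ and $S$ of positive order be bounded. Write
\[
v=\nabla S,\qquad\HS=\nabla^2S,\qquad\sigma=\triangle S,\qquad
\lambda=K^{-1}\rho^{1/2}\sigma .
\]
We call $\phi$ an \emph{expanding flow} if, at every point,
\begin{gather}
\rho+|\nabla\phi/\phi|+|U|+|\sigma|\leqslant K,\label{E1}\\
\HS\geqslant\lambda\,\mathrm{Id}\geqslant0,\qquad
-K\HS\leqslant\partial\HS\leqslant K\HS ,\label{E2}
\end{gather}
where $\partial$ is the derivative in any unit direction of $\R^{1+3}$.
\end{definition}

The essential requirement is that the phase is convex, so that no fluid element
is compressed. The flow may be subsonic or supersonic. Examples are constructed
in Appendix II.

Write $\langle F\rangle=\int F|\psi|^2$ for a function $F$ of the positions, and
let $D_j=\nabla_{x_j}-(\nabla\phi/\phi)(t,x_j)$. The \emph{modulated energy} is
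\begin{equation}
\E(t)=\frac12\sum_j\|D_j\psi\|^2+\Big\langle\sum_{i<j}V(x_i-x_j)-\sum_j\rho(t,x_j)\Big\rangle
+\frac n2\int\rho^2dx .
\label{eq:E}
\end{equation}
We denote by $E_0(t)$ its infimum over all normalized symmetric $\psi$. An
integration by parts shows that $\E(0)$ is the energy of
$e^{-i\sum S(0,x_j)}\psi(0)$ in the trap
$U_0=\triangle|\phi(0)|/(2|\phi(0)|)-|\phi(0)|^2$, minus the GP energy of
$|\phi(0)|$ in that trap. Our main result is the following.

\begin{theorem}[Main Theorem]\label{thm:main}
For all $K,R\geqslant1$ and $\varepsilon>0$ there is an
$\eta=\eta(K,R,\varepsilon)>0$ with the following property. Let $V$ be admissible
with $\alpha\leqslant\eta$, let $\phi$ be an expanding flow, and let $\psi$ solve
equation \eqref{eq:N}. Assume that

(a) the mass matches the particle number, that is, $1\leqslant m<\infty$ and
$|N-nm|\leqslant1$;

(b) the total expansion per unit mass is bounded, that is,
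\[
\int_0^\infty\!\!\int\rho\sigma\,dx\,dt\leqslant Km;
\]

(c) the initial datum has small modulated energy, that is, $\E(0)\leqslant\eta N$.

\noindent Then
\begin{equation}
\sup_{t\geqslant0}\frac1m\int\rho(t,z)\,d_R(t,z)\,dz\leqslant\varepsilon
\qquad\text{and}\qquad
\frac1m\int_0^\infty\!\!\int(\rho^2\sigma)(t,z)\,d_R(t,z)\,dz\,dt\leqslant\varepsilon .
\label{eq:main}
\end{equation}
\end{theorem}

We show in Section \ref{sec:main} that $E_0/N\to0$ as $\alpha\to0$, uniformly in
$N$. Hence the state prepared in Steps A and B satisfies (c). Since
$\frac d{dt}\int\rho\log\rho=-\int\rho\sigma$, condition (b) says that the gas
does not disperse, so the nonlinearity never becomes negligible. The first bound
in \eqref{eq:main} concerns the bulk of the gas. The second concerns the region
where the gas is being deformed, which at any given time may contain an
arbitrarily small fraction of the particles.

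The theory of Problem \ref{P1} starts with the energy bounds of Dyson
\cite{Dyson} and Lieb and Yngvason \cite{LY}. Lieb, Seiringer and Yngvason
\cite{LSY} derived the GP functional, and Lieb and Seiringer \cite{LS} proved
condensation in the GP limit. A recent preprint \cite{OAI} proves condensation
for the ground state of hard spheres in the thermodynamic limit.

For the dynamics with $m$ and $t$ fixed, the fundamental work is by Erd\H{o}s,
Schlein and Yau \cite{ESY1,ESY2}. The approach through the space-time bound of
Klainerman and Machedon \cite{KM} was developed in \cite{CP,Chen,CH}. Quantitative
derivations in the GP limit are due to Pickl \cite{Pickl}, to Benedikter, de
Oliveira and Schlein \cite{BOS}, and to Brennecke and Schlein \cite{BS}. Their
error bounds come from Gronwall's inequality. Such bounds become uniform in time
when $\phi$ decays; see \cite{Pickl,DL}. Without decay, Benedikter, Boccato and
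Morellini \cite{BBM} obtain an error linear in $t$ for a homogeneous condensate
in the mean-field scaling. Large systems have been treated for weak interactions
at high density, on bounded time intervals \cite{DFPP,PPS,FK}. We know of no
earlier derivation of a non-equilibrium solution which is uniform in $t$ and $N$
at the same time.

\subsection{Comparison with X. Chen \cite{Chen}}

The main theorem of \cite{Chen} concerns a quadratic trap and the interaction
$N^{3\beta-1}V_1(N^\beta x)$ with $\beta\leqslant2/7$. It gives convergence for
$m=1$ at each fixed time. Theorem \ref{thm:main} covers $\beta=1$, where the
coupling is the scattering length, and it holds for all $m$ and $t$ with one
error bound. On the other hand, \cite{Chen} allows every finite energy solution
and needs only a bound on the energy per particle. Theorem \ref{thm:main} does
not contain that result. In particular it says nothing about the breathing motion
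which follows a switch between two confining quadratic traps.

\subsection{The Stationary Version of the Main Theorem}

\begin{definition}\label{def:stat}
A \emph{stationary flow} is a time independent expanding flow $\phi$ with
$0<\int\rho\sigma\,dx<\infty$, for which there is a function $\tau$ such that
$v\cdot\nabla\tau=1$, $\int\rho e^{-|\tau|}dx<\infty$, and all derivatives of
$\tau$ of positive order are bounded.
\end{definition}

The function $\tau$ is the time of flight along the streamlines. A stationary
flow is a beam of infinite mass and finite nonzero flux which passes through a
nozzle formed by the static trap $U$.

\begin{theorem}\label{thm:ness}
Let $\phi$ be a stationary flow with trap $U$. For every admissible $V$ and every
large $L$ there is an expanding flow $\phi_L$ of finite mass $m_L$, with trap
$U_L$, such that
\[
\phi_L(t,x)=\phi(x),\quad U_L(t,x)=U(x)\qquad\text{for }|x|\leqslant L,\ 0\leqslant t\leqslant L,
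\]
and the following holds. Let $\psi_L$ solve equation \eqref{eq:N} with the trap
$U_L$ and $N=\lfloor nm_L\rfloor$. Assume that $\E(0)-E_0(0)$ is bounded as
$L\to\infty$. Then, for every $R\geqslant1$,
\[
\limsup_{T\to\infty}\ \limsup_{L\to\infty}\ \frac1T\int_0^T
\Tr\Big|\one_{\Lambda_R(0)}\Big(\frac{\gamma_L(t)}n-|\phi\rangle\langle\phi|\Big)\one_{\Lambda_R(0)}\Big|\,dt
\leqslant\varepsilon_R(\alpha),
\]
where the function $\varepsilon_R$ depends only on $\phi,K,R$ and
$\varepsilon_R(\alpha)\to0$ as $\alpha\to0$.
\end{theorem}

This is the order of limits by which non-equilibrium steady states are defined
\cite{Ruelle}. The bound on $\E(0)-E_0(0)$ is arbitrary and may depend on
$\alpha$. The theorem therefore also says that the gas forgets every initial
disturbance of finite energy, however large.

\section{Proof of the Main Theorem (Theorem \ref{thm:main})}\label{sec:main}

Both theorems follow from the next estimate and an approximation of $V$. Put
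\[
\Xi(d)=\min(d,d^2),\qquad\Theta(t)=\int\rho\sigma\,dx .
\]

\begin{theorem}\label{thm:apriori}
For $K,R\geqslant1$ there is a $c=c(K,R)>0$ such that the following holds for
every $\varepsilon>0$ and $\alpha\leqslant\alpha_0(K,R,\varepsilon)$. Let $V$ be
admissible and smooth, let $\phi$ be an expanding flow of finite mass, and let
$\psi$ be a finite energy solution of equation \eqref{eq:N} with any $N$. Then,
for all $T\geqslant0$,
\begin{gather}
\E(T)\geqslant cn\int\rho\,\Xi(d_R)(T,z)\,dz-\varepsilon(N+nm),\label{A1}\\
\E(T)+cn\int_0^T\!\!\int\rho^2\sigma\,\Xi(d_R)\,dz\,dt
\leqslant\E(0)+\varepsilon n\Big(\sup_t\Theta+\int_0^T\Theta\,dt\Big).\label{A2}
\end{gather}
\end{theorem}

The constants do not depend on the size of $V$, and so Theorem
\ref{thm:apriori} extends to every admissible $V$. To see this, choose smooth
radial nonincreasing $V_k\geqslant0$ with $V_k\uparrow V$ almost everywhere. Their
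scattering lengths increase to $\alpha$, so they are eventually admissible with
the constant $2K$. Estimate \eqref{A1} involves a single time and holds for any
state. It passes to $V$ because $V_k\leqslant V$.

For \eqref{A2}, let $\psi_k$ be the solution with potential $V_k$ and datum
$\psi(0)$. Monotone convergence of forms \cite{Simon} and the Dyson series in the
bounded potential $U$ give $\psi_k(t)\to\psi(t)$ in $L^2$. The modulated energies
satisfy $\limsup\E_k(0)\leqslant\E(0)$. By weak lower semicontinuity and Fatou's
lemma they also satisfy $\liminf\E_k(T)\geqslant\E(T)$. One more application of
Fatou's lemma gives \eqref{A2} for $V$.

We also need the following upper bound, which is proved in Appendix I.

\begin{lemma}\label{lem:trial}
Under condition (a), $E_0(t)\leqslant o(1)N$ as $\alpha\to0$, where $o(1)$
depends only on $\alpha$ and $K$.
\end{lemma}

Together with \eqref{A1} this gives $|E_0(t)|\leqslant o(1)N$.

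\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\Theta\leqslant Km$ by \eqref{E1}, and $\int_0^\infty\Theta\leqslant Km$
by (b). Apply Theorem \ref{thm:apriori} with some $\varepsilon'$ in place of
$\varepsilon$, and insert \eqref{A1} into \eqref{A2}. If
$\eta\leqslant\min(\alpha_0,\varepsilon')$, then for every $T$
\[
\int\rho\,\Xi(d_R)(T,z)\,dz+\int_0^T\!\!\int\rho^2\sigma\,\Xi(d_R)\,dz\,dt
\leqslant C(K,R)\,\varepsilon'm .
\]
The two weights have total mass $m$ and at most $K^2m$. Moreover
\begin{equation}
d\leqslant s+s^{-1}\Xi(d)\qquad\text{for }0<s\leqslant1 .
\label{eq:Xi}
\end{equation}
Choosing first $s$ and then $\varepsilon'$ small yields \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ness}]
Let $L'=C_0L$, with $C_0\geqslant2$ so large that $|\tau|<L'/2$ on
$\{|x|\leqslant L\}$ for all $L\geqslant 1$. Fix a smooth $g\geqslant0$ with
$g(s)=0$ for $s\leqslant0$ and $g(s)=s$ for $s\geqslant1$. For $t\in\R$ set
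\[
\tilde\phi(t,x)=\phi(x)\exp\big(-g(|\tau(x)-t|-L')\big).
\]
Since $v\cdot\nabla\tau=1$, the density $\tilde\rho=|\tilde\phi|^2$ solves
$\partial_t\tilde\rho+\dv(\tilde\rho v)=0$. Hence $\tilde\phi$ solves equation
\eqref{eq:GP} with the real trap
\[
\tilde U=\frac{\triangle\sqrt{\tilde\rho}}{2\sqrt{\tilde\rho}}-\frac{|v|^2}2-\tilde\rho ,
\]
which equals $U$ where $|\tau-t|<L'$. Because $\tilde\rho\leqslant\rho$, the
function $\tilde\phi$ is an expanding flow with a constant independent of $L$, and
$\Theta(t)\leqslant\Theta_*:=\int\rho\sigma$. The image of the measure $\rho\,dx$
under $\tau$ is locally finite and translation invariant. It is therefore a
multiple of Lebesgue measure, and $m_L$ is comparable to $L'$.

It follows that $|E_0(t)|\leqslant\varepsilon_1nL'$ for all $t$ and $L$, where
$0<\varepsilon_1=\varepsilon_1(\alpha)\to0$. This error grows with $L$. We remove
the growth by a good choice of the starting time. The function $E_0$ is
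continuous, because $t$ enters \eqref{eq:E} only through a bounded potential and
a constant. Let $t_0$ minimize $E_0(t)+8\varepsilon_1nt$ on $[-L'/2,L'/2]$.
Comparison with $t=-L'/2$ gives $t_0\leqslant-L'/4$. Thus
\[
E_0(t_0+T)\geqslant E_0(t_0)-8\varepsilon_1nT\qquad\text{for }0\leqslant T\leqslant L .
\]
Take $\phi_L(t)=\tilde\phi(t_0+t)$ and $U_L(t)=\tilde U(t_0+t)$, and measure time
from $t_0$. Let $E_*$ be the assumed bound on $\E(0)-E_0(0)$. Apply \eqref{A2}
with $R+2$ in place of $R$, and use $\E(T)\geqslant E_0(T)$. For $T\leqslant L$
we get
\[
cn\int_0^T\!\!\int_{|z|\leqslant1}\rho^2\sigma\,\Xi(d_{R+2}(t,z))\,dz\,dt
\leqslant E_*+8\varepsilon_1nT+\varepsilon n(1+T)\Theta_* .
\]
For $|z|\leqslant1$ we have $d_{R+2}(t,z)\geqslant d_R(t,0)$. Also $\sigma>0$
everywhere, by \eqref{E2} and $\int\rho\sigma>0$. Divide by $nT$, and let
$L\to\infty$ and then $T\to\infty$. The average of $\Xi(d_R(t,0))$ is then at most
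$C(\varepsilon_1+\varepsilon)$, and $\varepsilon$ may tend to zero with $\alpha$.
Inequality \eqref{eq:Xi} finishes the proof.
\end{proof}

\section{The Modulated Energy}

From now on $V$ is smooth. We may assume that $\psi$ is a Schwartz function,
because the flow of equation \eqref{eq:N} preserves the Schwartz class and is
continuous on $H^1$. Define the \emph{stress}
\[
\mathcal T=\sum_j\int\overline{D_j\psi}\cdot\HS(x_j)D_j\psi
-\sum_{i<j}\big\langle(v(x_i)-v(x_j))\cdot\nabla V(x_i-x_j)\big\rangle .
\]
Since $S$ is convex and $V$ is nonincreasing, each of the two sums, taken with
its sign, has nonnegative integrands.

\begin{lemma}\label{lem:id}
We have $\frac d{dt}\E=-\mathcal D$, where
\[
\mathcal D=\mathcal T-\Big\langle\sum_j(\rho\sigma)(x_j)\Big\rangle+\frac n2\int\rho^2\sigma\,dx .
\]
\end{lemma}

\begin{proof}
As in \cite{LSY}, write $\psi=F\prod_j\phi(t,x_j)$. Then
$D_j\psi=\nabla_jF\prod\phi$. Put
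\[
d\mu=\prod_j\rho(t,x_j)\,dx_j,\qquad
P=\sum_{i<j}V(x_i-x_j)-\sum_j\rho(t,x_j),\qquad
\mathbf D=\partial_t+\sum_jv(x_j)\cdot\nabla_j .
\]
Equations \eqref{eq:GP} and \eqref{eq:N} give $\mathbf DF=-i\mathcal HF$, where
\[
\mathcal HF=-\sum_j\frac1{2\rho(x_j)}\dv_j\big(\rho(x_j)\nabla_jF\big)+PF .
\]
This is the operator of the form $\int(\frac12|\nabla F|^2+P|F|^2)\,d\mu$. By the
continuity equation, $\frac d{dt}\int Z\,d\mu=\int\mathbf DZ\,d\mu$. Also
$\mathbf D\nabla_jF=\nabla_j\mathbf DF-\HS(x_j)\nabla_jF$. The derivative of the
form is therefore
\[
2\Re\int\overline{\mathcal HF}\,\mathbf DF\,d\mu
-\sum_j\int\overline{\nabla_jF}\cdot\HS(x_j)\nabla_jF\,d\mu+\int(\mathbf DP)|F|^2d\mu .
\]
The first term vanishes. To conclude, use
$(\partial_t+v\cdot\nabla)\rho=-\rho\sigma$ and
$\frac d{dt}\int\rho^2=-\int\rho^2\sigma$.
\end{proof}

Suppose that the gas has local density $n\nu$, and that $\mathcal T$ were at
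least the ground state pressure $\frac n2\int\sigma\nu^2$. Then we would have
$\mathcal D\geqslant\frac n2\int\sigma(\nu-\rho)^2\geqslant0$, and no Gronwall
argument would be needed. In gas dynamics this sign is the reason why rarefaction
waves are stable in the relative entropy method \cite{Dafermos,FKr}. For a
modulated energy in the quantum many-body problem on bounded time intervals, see
\cite{CSWZ}.

The difficulty is that the pair correlation which minimizes the stress is not the
one which minimizes the energy. The desired bound thus has no reason to hold at a
given time. We show that it holds after subtracting the time derivative of a
small observable. Decompositions of this kind are familiar from the non-gradient
method for stochastic particle systems \cite{Varadhan}. In our setting it is
essential that no multiple of $\E$, however small, appears as an error.

\section{Proof of Theorem \ref{thm:apriori}}\label{sec:proof}

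\begin{notation}
We fix a small $\delta>0$ and put
\[
\theta=\delta^4,\qquad p=\delta^{-5},\qquad\ell=(p/n)^{1/3},\qquad
b=\alpha^{2/5},\qquad B=\{|r|\leqslant b\}.
\]
The constants $c$ and $C$ depend only on $K$ and $R$. The symbol $o(1)$ denotes a
quantity which tends to zero as $\alpha\to0$ with $K,R,\delta$ fixed, uniformly
in everything else. We have $\alpha\ll b\ll\ell\ll1$ and
\begin{equation}
\alpha/b^2=\alpha^{1/5},\qquad(n|B|)^{-1}=3\alpha^{-1/5}.
\label{eq:scales}
\end{equation}
\end{notation}

By \eqref{E1} and \eqref{E2}, each of $\rho,\sigma,\lambda,\HS$ changes by a
factor of at most $e^{Cs}$ over a distance $s$. We use this without comment.

For a pair $i<j$ let $X_{ij}=(x_i+x_j)/2$ and
$s_{ij}=\min_{k\neq i,j}|x_k-X_{ij}|$. We replace $V$ by the soft potential
\[
\mathcal U_{ij}=\frac1{n|B|}\one\{|x_i-x_j|\leqslant b,\ s_{ij}\geqslant3b\}.
\]
Let $\mathcal I_j$ be the set of configurations in which every other particle is
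farther than $b$ from $x_j$. Put
\[
\mathcal K=\frac12\sum_j\|D_j\psi\|^2+\sum_{i<j}\langle V(x_i-x_j)\rangle,\qquad
\mathcal R=\sum_j\int(\rho\sigma)(x_j)\big(|\psi|^2+|D_j\psi|^2\big).
\]

\begin{theorem}[Main Auxiliary Theorem]\label{thm:stress}
There is a real $C^1$ function $G(t)$ with $|G|\leqslant o(1)\mathcal R$ such that
\begin{equation}
\mathcal T\geqslant\sum_j\int_{\mathcal I_j}\lambda(x_j)|D_j\psi|^2
+(1-o(1))\sum_{i<j}\big\langle(\sigma\one_{\rho\geqslant2\theta})(X_{ij})\,\mathcal U_{ij}\big\rangle
+\frac{dG}{dt}-o(1)\mathcal R .
\label{eq:stress}
\end{equation}
Moreover, for every state $\psi$,
\begin{equation}
\mathcal K\geqslant\frac12\sum_j\int_{\mathcal I_j}|D_j\psi|^2
+(1-o(1))\sum_{i<j}\langle\mathcal U_{ij}\rangle-o(1)(\mathcal K+N).
\label{eq:dyson}
\end{equation}
\end{theorem}

\begin{proof}
See Section \ref{sec:stress}. Estimate \eqref{eq:dyson} is a form of Dyson's lemma
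\cite{Dyson,LY}. The new estimate is \eqref{eq:stress}.
\end{proof}

We next localize to the small cubes $Q(z)=\Lambda_\ell(z)$. Let $Q^-(z)$ consist
of the points of $Q(z)$ at distance at least $3b$ from its boundary. Let $W$ be
either $V$ or $-x\cdot\nabla V$. Define
\begin{align*}
\nu(z)&=\frac1p\#\{j:x_j\in Q(z)\},&
\kappa(z)&=\frac1p\sum_j\int_{\{x_j\in Q(z)\}}|D_j\psi|^2,\\
\mathsf u(z)&=\frac1p\sum_{i<j}\big\langle\one_{Q^-(z)}(X_{ij})\,\mathcal U_{ij}\big\rangle,&
\mathsf w(z)&=\frac1p\sum_{i<j}\big\langle\one_{\{x_i,x_j\in Q(z)\}}W(x_i-x_j)\big\rangle .
\end{align*}
Let $\kappa^\circ$ be defined as $\kappa$, with the $j$th integral restricted to
$\mathcal I_j$. Note that $\nu(z)$ is a function of the positions and that
$n\int\nu\,dz=N$.

Let $e(\nu)=\nu^2/2$ for $\nu\leqslant K+1$, and continue $e$ by its tangent line
for $\nu>K+1$. Since $\rho\leqslant K$, we have $e(\nu)\leqslant(K+1)\nu$ and
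\begin{equation}
\Phi(z):=e(\nu)-\rho\nu+\frac{\rho^2}2\geqslant\frac12\Xi(|\nu-\rho|).
\label{eq:Phi}
\end{equation}
The following two propositions are proved in Section \ref{sec:local}.

\begin{proposition}\label{prop:box}
Fix $s\geqslant2/p$. For $\alpha$ small, for all $z$ and both choices of $W$,
\begin{gather}
\kappa+\mathsf w\geqslant\frac s{20}\langle\nu\one_{\nu\geqslant s}\rangle,\label{B1}\\
\mathsf u+\delta^3(\kappa+\mathsf w)\geqslant(1-o(1))\langle e(\nu)\rangle-\langle\nu\rangle/p .\label{B2}
\end{gather}
\end{proposition}

\begin{proposition}\label{prop:bec}
With $\Lambda^+=\Lambda_{R+2}(z)$ we have
\begin{equation}
\Xi(d_R(z))\leqslant C\int_{\Lambda^+}\big(\kappa^\circ+\langle\Phi\rangle+o(1)\kappa\big)+o(1),
\qquad d_R(z)\leqslant C+\int_{\Lambda^+}\langle\nu\rangle .
\label{eq:bec}
\end{equation}
\end{proposition}

We now prove Theorem \ref{thm:apriori} in four steps.

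\medskip\noindent\textbf{Step I.} We prove \eqref{A1}. Take $W=V$. Then
\[
\sum_{i<j}\langle\mathcal U_{ij}\rangle\geqslant n\int\mathsf u,\qquad
n\int(\kappa+\mathsf w)\leqslant2\mathcal K,\qquad
\Big\langle\sum_j\rho(x_j)\Big\rangle\leqslant n\int\rho\langle\nu\rangle+o(1)N .
\]
Hence \eqref{eq:dyson} and \eqref{B2} give
\[
\E\geqslant\frac n2\int(\kappa^\circ+\langle\Phi\rangle)\,dz-C\delta(\mathcal K+N).
\]
Multiply the first bound in \eqref{eq:bec} by $n\rho(z)$ and integrate. Using
$\mathcal K\leqslant\E+KN$, we obtain
\[
(1+C\delta)\E\geqslant cn\int\rho\,\Xi(d_R)\,dz-C\delta(N+nm).
\]
This is \eqref{A1} when $\delta$ is small.

\medskip\noindent\textbf{Step II.} We prove a crude bound on $\mathcal D$. From
here on $W=-x\cdot\nabla V$. Put
\[
\mathcal M=\mathcal T+n\Theta,\qquad Y=\int\rho^2\sigma\,\Xi(d_R)\,dz .
\]
For $r=x_i-x_j$ we have $v(x_i)-v(x_j)=\int_0^1\HS(x_j+sr)r\,ds$, and
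$-\nabla V(r)$ is a nonnegative multiple of $r$. Thus $\HS\geqslant\lambda$ implies
\begin{equation}
\mathcal T\geqslant\frac n2\int\lambda(\kappa+\mathsf w)\,dz .
\label{eq:raw}
\end{equation}
We also have $\rho\sigma=K\rho^{1/2}\lambda\leqslant K^{3/2}\lambda$. Splitting
according to $\nu<s$ or $\nu\geqslant s$ and using \eqref{B1}, we find
\[
n\int\rho\sigma\langle\nu\rangle\,dz\leqslant sn\Theta+\frac{40K^{3/2}}s\mathcal T .
\]
The left side equals $(1+o(1))\langle\sum_j(\rho\sigma)(x_j)\rangle$. The choice
$s=100K^{3/2}$ therefore gives
\begin{equation}
\mathcal R+n\int\rho\sigma\langle\nu\rangle\,dz\leqslant C\mathcal M,\qquad
\mathcal M\leqslant2\mathcal D+Cn\Theta .
\label{eq:M}
\end{equation}
By the second bound in \eqref{eq:bec}, $nY\leqslant C\mathcal M$. Consequently
\begin{equation}
\mathcal D\geqslant cnY-Cn\Theta .
\label{eq:crude}
\end{equation}

\medskip\noindent\textbf{Step III.} We prove a sharp bound on $\mathcal D$. Let
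$\Omega=\{z:\rho(t,z)\geqslant3\theta\}$. The first term on the right of
\eqref{eq:stress} is at least $\frac n2\int\lambda\kappa^\circ$. The second is at
least $(1-o(1))n\int_\Omega\sigma\mathsf u$. On $\Omega$ we have
$\delta^3\sigma\leqslant K\delta\lambda$ and $1/p\leqslant\delta\rho$. So
\eqref{B2}, \eqref{eq:raw} and \eqref{eq:M} give
\[
n\int_\Omega\sigma\mathsf u\geqslant(1-o(1))\,n\int_\Omega\sigma\langle e(\nu)\rangle-C\delta\mathcal M .
\]
Outside $\Omega$ we have $\rho\sigma\leqslant C\delta^2\lambda$. There we use
\eqref{B1} with $s=\delta$ and get
\[
n\int_{\Omega^c}\rho\sigma\langle\nu\rangle
\leqslant\delta n\Theta+C\delta\,n\int\lambda(\kappa+\mathsf w)\leqslant C\delta\mathcal M .
\]
Insert these bounds into the definition of $\mathcal D$, and write
$e(\nu)=\Phi+\rho\nu-\rho^2/2$. The result is
\[
\mathcal D\geqslant\frac n2\int_\Omega\big(\lambda\kappa^\circ+\sigma\langle\Phi\rangle\big)\,dz
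+\frac{dG}{dt}-C\delta\mathcal M .
\]
Now we estimate $Y$. If $\Lambda_{R+2}(z)\subset\Omega$, we use the first bound in
\eqref{eq:bec} together with $\rho^2\sigma\leqslant C\min(\lambda,\sigma)$.
Otherwise $\rho(z)\leqslant C\theta$. By the second bound in \eqref{eq:bec}, such
$z$ contribute at most $C\theta\mathcal M$ to $nY$. Hence
\begin{equation}
\mathcal D\geqslant cnY+\frac{dG}{dt}-C\delta\mathcal M,\qquad|G|\leqslant o(1)\mathcal M .
\label{eq:sharp}
\end{equation}

\medskip\noindent\textbf{Step IV.} We integrate in time. Let
$\zeta(t)=\min(1,t/\delta,(T-t)/\delta)$. Add $\zeta$ times \eqref{eq:sharp} to
$1-\zeta$ times \eqref{eq:crude}, and integrate over $[0,T]$. We have
\[
\Big|\int_0^T\zeta\frac{dG}{dt}\Big|\leqslant\frac1\delta\int_0^T|G|\leqslant o(1)\int_0^T\mathcal M,
\qquad\int_0^T(1-\zeta)\Theta\leqslant2\delta\sup_t\Theta .
\]
Bounding $\mathcal M$ by \eqref{eq:M}, we arrive at
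\[
(1+C\delta)\int_0^T\mathcal D\,dt\geqslant cn\int_0^TY\,dt
-C\delta n\Big(\sup_t\Theta+\int_0^T\Theta\,dt\Big).
\]
By Lemma \ref{lem:id}, $\int_0^T\mathcal D\,dt=\E(0)-\E(T)$. This proves
\eqref{A2} and hence Theorem \ref{thm:apriori}.

\begin{remark}
The trap need not be tuned exactly. Add to $U$ in equation \eqref{eq:N} a smooth
potential $U'(t,x)$ with bounded derivatives, $|U'|\leqslant K$ and
$|\nabla U'|\leqslant\delta\rho\sigma$. This changes $d\E/dt$ by at most
$\sum_j\int|\nabla U'(x_j)||\psi||D_j\psi|\leqslant C\delta\mathcal M$. The proof
of Theorem \ref{thm:stress} uses only a bound on the size of the trap. Thus
\eqref{A2} still holds, and small errors in the trap do not accumulate in time.
\end{remark}

\section{The Lower Bound on the Stress (Proof of Theorem \ref{thm:stress})}\label{sec:stress}

We begin with two particles. In the relative variable $r$ their Hamiltonian is
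$h=-\triangle+V$. For a real symmetric matrix $A\geqslant0$ their stress is the
nonnegative form
\[
\mathfrak t_A(u,u')=\int_B2\nabla\bar u\cdot A\nabla u'-(Ar\cdot\nabla V)\,\bar uu' .
\]
In the next lemma, norms of functions are taken on $B$.

\begin{lemma}\label{lem:two}
(a) There are self-adjoint operators $G_A$ on $L^2(\R^3)$, linear in $A$, with
smooth kernels supported inside $B\times B$ and $\|G_A\|\leqslant C|A|\alpha/b$,
such that for all $A\geqslant0$ and $u\in H^1(B)$
\[
\mathfrak t_A(u,u)\geqslant\frac{\tr A}{n|B|}\|u\|^2+\langle u,i[h,G_A]u\rangle
-o(1)\tr A\,\|u\|_{H^1}^2 .
\]
(b) For $W=V$ and for $W=-r\cdot\nabla V$,
\[
\int_B|\nabla u|^2+W|u|^2\geqslant\frac1{n|B|}\|u\|^2-o(1)\|u\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Let $f$ be the minimizer in \eqref{eq:alpha}. It is radial and positive, it solves
$hf=0$, and it equals $1-\alpha/|r|$ outside the support of $V$. Since $|r|^2f'$ is
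nondecreasing, $0\leqslant f'\leqslant\alpha/|r|^2$. Choose a smooth radial cutoff
$0\leqslant\chi\leqslant1$ which equals $1$ for $|r|\leqslant b/2$ and is
supported inside $B$. Choose a smooth probability density $\omega$ supported in
$\{b/2<|r|<b\}$. We take both to be dilates by $b$ of fixed functions. Define
\[
\tilde f=1-\chi(1-f),\qquad y=\chi\,Ar\cdot\nabla f,\qquad
G_A=i\big(|\omega\rangle\langle y|-|y\rangle\langle\omega|\big).
\]
Then $\|y\|\leqslant C|A|\alpha b^{1/2}$ and $\|\omega\|\leqslant Cb^{-3/2}$, which
gives the bound on $\|G_A\|$. We may assume $\tr A=1$.

The differential operator of the form $\mathfrak t_A$ is a commutator:
\[
\mathsf t=-2\dv A\nabla-Ar\cdot\nabla V=[h,Ar\cdot\nabla].
\]
Hence $\mathsf tf=h(Ar\cdot\nabla f)$, and so
\begin{equation}
\mathsf t\tilde f=hy+q,\qquad
\operatorname{supp}q\subset\{b/2\leqslant|r|\leqslant b\},\qquad|q|\leqslant C\alpha b^{-3}.
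\label{eq:key}
\end{equation}
Thus the singular part of $\mathsf t\tilde f$ lies exactly in the range of $h$.
This is why no norm of $V$ enters our estimates.

We compute the stress of $f$ over all of $\R^3$. Put $y_0=Ar\cdot\nabla f$, so
that $y_0=\alpha\,r\cdot Ar/|r|^3$ for large $|r|$. Green's formula,
$\mathsf tf=hy_0$ and $hf=0$ give
\begin{align*}
\int_{\R^3}2\nabla f\cdot A\nabla f-(Ar\cdot\nabla V)f^2
&=\lim_{s\to\infty}\int_{|r|=s}\Big(2f\,\frac r{|r|}\cdot A\nabla f-f\,\partial_{|r|}y_0+y_0\,\partial_{|r|}f\Big)\\
&=\frac{8\pi\alpha}3+\frac{4\pi\alpha}3=\frac1n .
\end{align*}
The region $|r|\geqslant b/2$ contributes $O(\alpha^2/b)$ to this integral, and
also to $\mathfrak t_A(\tilde f,\tilde f)$ and $\mathfrak t_A(\tilde f,f)$. By
\eqref{eq:key} and $hf=0$ we have $\mathfrak t_A(\tilde f,f)=\int qf$. Therefore
\begin{equation}
\mathfrak t_A(\tilde f,\tilde f)=\frac1n+O(\alpha^2/b),\qquad\int q=\frac1n+O(\alpha^2/b).
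\label{eq:const}
\end{equation}

Let $u_0=\int\omega u$. Then $|u_0|\leqslant Cb^{-3/2}\|u\|$, and Poincar\'e's
inequality gives $\|u-u_0\|\leqslant Cb\|\nabla u\|$. Expand the inequality
$\mathfrak t_A(u-u_0\tilde f,u-u_0\tilde f)\geqslant0$. Since $\tilde f$ is constant
near $\partial B$, we may use \eqref{eq:key} without boundary terms. We get
\[
\mathfrak t_A(u,u)\geqslant2\Re\big(\bar u_0\langle hy,u\rangle\big)
+2\Re\big(\bar u_0\langle q,u\rangle\big)-|u_0|^2\mathfrak t_A(\tilde f,\tilde f).
\]
By \eqref{eq:key} and \eqref{eq:const}, the last two terms add up to
\[
\frac{|u_0|^2}n+O\Big(\frac\alpha{b^2}\|u\|\|\nabla u\|+\frac{\alpha^2}{b^4}\|u\|^2\Big).
\]
Replacing $|u_0|^2$ by $\|u\|^2/|B|$ produces an error of the same size. For the
first term, direct computation gives
\[
\langle u,i[h,G_A]u\rangle=2\Re\big(\bar u_0\langle hy,u\rangle\big)
-2\Re\big(\langle u,h\omega\rangle\langle y,u\rangle\big).
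\]
Here $h\omega=-\triangle\omega$, so
$|\langle u,h\omega\rangle|\leqslant Cb^{-5/2}\|\nabla u\|$. The last product is
then at most $C\alpha b^{-2}\|u\|\|\nabla u\|$. By \eqref{eq:scales} all these
errors are $o(1)\|u\|_{H^1}^2$, and (a) follows.

For (b), let $f_W$ and $\alpha_W\leqslant K\alpha$ be the scattering solution and
the scattering length of $W$. Repeat the argument with the form of
$-\triangle+W$, with $f_W$ in place of $f$, and with $y=0$. This gives the claim
with $4\pi\alpha_W$ in place of $1/n$. It remains to check that
$\alpha_W\geqslant\alpha$ for $W=-r\cdot\nabla V$. Since $f_W$ is nondecreasing,
\[
\int Wf_W^2=3\int Vf_W^2+\int V\,r\cdot\nabla f_W^2\geqslant\int Vf_W^2 ,
\]
and \eqref{eq:alpha} gives $\alpha_W\geqslant\alpha$.
\end{proof}

We pass to $N$ particles. Let
\[
\mathcal P_{ij}=\{|x_i-x_j|\leqslant b,\ s_{ij}\geqslant2b\},\qquad
I_{ij}=\min\big(1,(s_{ij}/b-2)_+\big).
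\]
On $\mathcal P_{ij}$ every third particle is at distance at least $3b/2$ from
$x_i$ and $x_j$. This has three consequences.

\begin{itemize}
\item[(i)] For fixed $i$, the set $\mathcal I_i$ and the sets $\mathcal P_{ij}$,
$j\neq i$, are pairwise disjoint.
\item[(ii)] On $\mathcal P_{ij}$ we have $V(x_i-x_k)=V(x_j-x_k)=0$ for $k\neq i,j$.
\item[(iii)] In any configuration, the centers $X_{ij}$ of the pairs for which
$\mathcal P_{ij}$ holds are at least $3b/2$ apart. So each particle is within
$3b$ of at most $C$ such centers.
\end{itemize}

For the pair $(i,j)$ we use the variables $r=x_i-x_j$, $X=X_{ij}$ and
$(x_k)_{k\neq i,j}$. The function $I_{ij}$ does not depend on $r$. Let
$g=g_0(\rho/\theta)$, where $g_0$ is smooth, $0\leqslant g_0\leqslant1$, $g_0=0$ on
$[0,1]$ and $g_0=1$ on $[2,\infty)$. Put $\beta=\alpha^{1/10}$ and
\[
A(t,X)=(1-2\beta)\,g\HS(t,X),\qquad M_{ij}=I_{ij}\,G_{A(t,X)},\qquad
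G(t)=\sum_{i<j}\langle\psi,M_{ij}\psi\rangle ,
\]
where $G_A$ acts in the variable $r$. By \eqref{E1}, \eqref{E2} and the continuity
equation,
\begin{equation}
|A|+|\nabla_{t,X}A|\leqslant C\sigma\one_{\rho\geqslant\theta}\leqslant C\theta^{-1}\rho\sigma .
\label{eq:A}
\end{equation}
Since $M_{ij}=\one_{\mathcal P_{ij}}M_{ij}\one_{\mathcal P_{ij}}$, property (i)
gives $|G|\leqslant C\theta^{-1}(\alpha/b)\mathcal R=o(1)\mathcal R$.

\medskip\noindent\emph{The lower bound.} By (i) we may keep from $\mathcal T$ the
kinetic term of particle $j$ on $\mathcal I_j$, and the terms of the pair $(i,j)$
on $\mathcal P_{ij}$. We multiply the latter by $I_{ij}g(X)\leqslant1$ and discard
everything else. On the segment from $x_i$ to $x_j$ we have
$\HS\geqslant e^{-Kb}\HS(X)$. By Cauchy--Schwarz and \eqref{E1},
\[
\overline{D_i\psi}\cdot\HS D_i\psi\geqslant
(1-\beta)\overline{\nabla_i\psi}\cdot\HS\nabla_i\psi-\beta^{-1}K^2\sigma|\psi|^2 .
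\]
Finally $\nabla_i=\frac12\nabla_X+\nabla_r$ and $\nabla_j=\frac12\nabla_X-\nabla_r$.
Let $u$ denote $\psi$ as a function of $r\in B$, with the other variables fixed.
The pair $(i,j)$ then contributes at least the integral, over the other
variables, of
\[
I_{ij}\Big(\mathfrak t_{A}(u,u)-2\beta^{-1}K^2(g\sigma)(X)\|u\|^2\Big).
\]
We apply Lemma \ref{lem:two}(a). Since $\beta^{-1}=o(1)(n|B|)^{-1}$, the negative
term is absorbed by the main term of the lemma. By \eqref{eq:A} and (i), the error
terms of the lemma add up to $o(1)\mathcal R$. We obtain \eqref{eq:stress} with
$dG/dt$ replaced by $\sum_{i<j}\langle\psi,i[h_{ij},M_{ij}]\psi\rangle$, where
$h_{ij}=-\triangle_r+V(r)$.

\medskip\noindent\emph{The time derivative.} Let $H$ be the Hamiltonian of equation
\eqref{eq:N}. It remains to show that
\begin{equation}
\sum_{i<j}\big|\langle\psi,(\partial_tM_{ij}+i[H-h_{ij},M_{ij}])\psi\rangle\big|
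\leqslant o(1)\mathcal R .
\label{eq:rest}
\end{equation}
The kinetic part of $H-h_{ij}$ is
$-\frac14\triangle_X-\frac12\sum_{k\neq i,j}\triangle_k$. The potentials which
involve neither $x_i$ nor $x_j$ commute with $M_{ij}$. By (ii), the products of
$M_{ij}$ with $V(x_i-x_k)$ and $V(x_j-x_k)$ vanish. The terms $\partial_tM_{ij}$
and $[U(x_i)+U(x_j),M_{ij}]$ contribute at most $C\theta^{-1}(\alpha/b)\mathcal R$,
exactly as in the bound on $G$.

Let $Z$ be one of the variables $X$, $x_k$. The operator $M_{ij}$ is a Lipschitz
function of $Z$, and
\[
|\langle\psi,[\triangle_Z,M_{ij}]\psi\rangle|\leqslant2|\langle\nabla_Z\psi,(\nabla_ZM_{ij})\psi\rangle| .
\]
The operator $\nabla_ZM_{ij}$ is supported in $\mathcal P_{ij}$. Its norm in the
variable $r$ is at most $C\theta^{-1}\alpha b^{-2}(\rho\sigma)(X)$. For $Z=x_k$ it
vanishes unless $x_k$ is the third particle nearest to $X$ and $|x_k-X|\leqslant3b$.
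Denote this event by $\mathcal N_{ijk}$; it does not depend on $r$. The kinetic
commutators are thus bounded by
\[
\frac{C\alpha}{\theta b^2}\sum_{i<j}\int_{\mathcal P_{ij}}(\rho\sigma)(X_{ij})
\Big(|\psi|^2+|\nabla_i\psi|^2+|\nabla_j\psi|^2+\sum_k\one_{\mathcal N_{ijk}}|\nabla_k\psi|^2\Big).
\]
By (i), (iii) and \eqref{E1} this is at most $C\theta^{-1}\alpha^{1/5}\mathcal R$.
We have proved \eqref{eq:rest}, and with it \eqref{eq:stress}.

For \eqref{eq:dyson} we decompose $\mathcal K$ in the same way. On
$\mathcal P_{ij}$ we have
\[
\tfrac12\big(|D_i\psi|^2+|D_j\psi|^2\big)\geqslant(1-\beta)|\nabla_r\psi|^2-\beta^{-1}K^2|\psi|^2 .
\]
Lemma \ref{lem:two}(b) with $W=V$ and property (i) now give \eqref{eq:dyson}. This
completes the proof of Theorem \ref{thm:stress}.

\section{The Local Estimates (Proof of Propositions \ref{prop:box} and \ref{prop:bec})}\label{sec:local}

\subsection{Proof of Proposition \ref{prop:box}}

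This is the cell method of Lieb and Yngvason \cite{LY}, simplified by the fact
that we need only a bounded number of particles at a time. Write $Q=Q(z)$. Split
the configuration space according to the set of particles which lie in $Q$, and
fix the positions of the other particles. It suffices to prove \eqref{B1} and
\eqref{B2} on each piece.

Let first $k$ be fixed as $\alpha\to0$. On $Q^k$ consider
$\mathcal U^Q=\sum_{i<j\leqslant k}\one_{Q^-}(X_{ij})\,\mathcal U_{ij}$. Particles
outside $Q$ do not affect this function. Since $b\ll\ell$ and $n\ell^3=p$, its mean
value is $(1-o(1))k(k-1)/2p$. Its supremum is at most $3k\alpha^{-1/5}$. Let $F_0$
be the mean value of $F\in H^1(Q^k)$. We have
\[
|F|^2\geqslant(1-\alpha^{1/5})|F_0|^2-\alpha^{-1/5}|F-F_0|^2,\qquad
\|F-F_0\|^2\leqslant\ell^2\|\nabla F\|^2 ,
\]
and $\alpha^{-2/5}\ell^2=o(1)$. Hence
\begin{equation}
\int\mathcal U^Q|F|^2\geqslant(1-o(1))\frac{k(k-1)}{2p}\|F\|^2-o(1)\|\nabla F\|^2 .
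\label{eq:cell}
\end{equation}
Apply Lemma \ref{lem:two}(b) on the disjoint pair regions of these $k$ particles,
and then use \eqref{eq:cell}. For $k\geqslant2$ and $\alpha$ small we get
\begin{equation}
\|\nabla F\|^2+\sum_{i<j\leqslant k}\int W(x_i-x_j)|F|^2\geqslant\frac{k^2}{8p}\|F\|^2 .
\label{eq:cellW}
\end{equation}
We use these bounds for $F=\psi/\prod_j\phi(x_j)$. The weight
$\prod_{j\leqslant k}\rho(x_j)$ is constant on $Q^k$ up to a factor $1+o(1)$. So
both bounds hold, up to such a factor, with $\psi$ and $D_j\psi$ in place of $F$
and $\nabla_jF$.

Suppose now that $Q$ contains $k\geqslant sp$ particles, where $k$ is arbitrary.
Let $k_0=\lceil sp\rceil\geqslant2$. Form at least $k/2k_0$ disjoint groups of $k_0$
particles, and drop all other nonnegative terms. Apply \eqref{eq:cellW} to each
group, with the remaining particles fixed. The total is at least
$(1-o(1))kk_0/16p\geqslant ks/20$. Dividing by $p$ gives \eqref{B1}.

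For \eqref{B2} put $s_*=20(K+1)\delta^{-3}$. On the pieces with $\nu\geqslant s_*$,
estimate \eqref{B1} bounds $\delta^3(\kappa+\mathsf w)$ from below by
$(K+1)\nu\geqslant e(\nu)$. On the other pieces $k$ is bounded. There
\eqref{eq:cell} bounds $\mathsf u+\delta^3\kappa$ from below by
$(1-o(1))\nu(\nu-1/p)/2$. Since $\nu^2/2\geqslant e(\nu)$, this proves \eqref{B2}.

\subsection{Proof of Proposition \ref{prop:bec}}

We follow the argument of Lieb and Seiringer \cite{LS}. Let $\Lambda=\Lambda_R(z)$
and $\Lambda'=\Lambda_{R+1}(z)$, and let $N_\Lambda$ and $N_{\Lambda'}$ be the
numbers of particles in these cubes. The number $N_\Lambda/n$ lies between the
integrals of $\nu$ over $\Lambda_{R-\ell}(z)$ and over $\Lambda_{R+\ell}(z)$. This
gives the second bound in \eqref{eq:bec}. By \eqref{eq:Phi},
$|\nu-\rho|\leqslant\sqrt{2\Phi}+2\Phi$. Therefore
\begin{equation}
\Big|\frac{N_\Lambda}n-\int_\Lambda\rho\Big|\leqslant\int_{\Lambda^+}\big(\sqrt{2\Phi}+2\Phi\big)+C\ell,
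\qquad\frac{N_{\Lambda'}}n\leqslant C_1+3\int_{\Lambda^+}\Phi ,
\label{eq:count}
\end{equation}
with $C_1=C_1(K,R)$. Put
\[
\Gamma=\frac1n\one_\Lambda\gamma\one_\Lambda,\qquad
J=\int_{\Lambda^+}\big(\kappa^\circ+\langle\Phi\rangle+(n|B|)^{2/3}\kappa\big).
\]
Let $\Pi$ be the orthogonal projection onto the functions supported in $\Lambda$
which are orthogonal to $\phi$. We claim that $\Tr\Pi\Gamma\leqslant CJ$.

We have $n\Tr\Pi\Gamma=\sum_j\|\Pi_j\psi\|^2$. Fix $j$ and the positions of the
other particles. Let $O\subset\Lambda$ be the set of points within $b$ of one of
them. On $\Lambda$ the function $\rho$ is comparable to a constant. The
Poincar\'e--Sobolev inequality for $\psi/\phi(x_j)$ and H\"older's inequality give
\[
\int|\Pi_j\psi|^2dx_j\leqslant C\Big(\int_\Lambda|D_j\psi|^{6/5}dx_j\Big)^{5/3}
\leqslant C\int_{\Lambda\setminus O}|D_j\psi|^2dx_j+C|O|^{2/3}\int_\Lambda|D_j\psi|^2dx_j .
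\]
If at most $2C_1n$ of the other particles lie in $\Lambda'$, then
$|O|\leqslant2C_1n|B|$, and we use this bound. Otherwise we use the trivial bound
$\int_\Lambda|\psi|^2dx_j$. By \eqref{eq:count}, the trivial bounds add up to at most
\[
\big\langle N_{\Lambda'}\one_{N_{\Lambda'}>2C_1n}\big\rangle\leqslant6n\int_{\Lambda^+}\langle\Phi\rangle .
\]
This proves the claim. Since $\Gamma\geqslant0$, Cauchy--Schwarz and
\eqref{eq:count} now give
\[
d_R(z)\leqslant2\big(\Tr\Gamma\,\Tr\Pi\Gamma\big)^{1/2}+\Tr\Pi\Gamma
+\Big|\Tr\Gamma-\int_\Lambda\rho\Big|\leqslant C\big(J^{1/2}+J+\ell\big).
\]
As $n|B|=o(1)$, this implies the first bound in \eqref{eq:bec}.

\section{Conclusion}

We have derived the GP equation for expanding flows with an error that depends
neither on time nor on the number of particles. For stationary flows, the long
time average of the interacting gas at fixed density is, in the dilute limit, a
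complete local condensate in the GP state. The reason is Theorem
\ref{thm:stress}. After averaging in time, the pressure of the gas is at least
that of the ground state, up to errors which the stress itself absorbs.

This is a solution of Problem \ref{P2} for a class of flows, not for all of them.
The proof uses the convexity of the phase in an essential way, and it gives no
information on flows with compression. The condensation we prove is local; we do
not prove phase coherence across an arbitrarily large cloud. In our examples the
flow is prescribed and the trap is computed from it. It would be useful to know
which prescribed traps support an expanding flow.

\section{Appendix I: Proof of Lemma \ref{lem:trial}}

We use a Jastrow trial state, in the spirit of \cite{Dyson,LSY}. Let $\tilde f$ be
as in the proof of Lemma \ref{lem:two}, now for a general admissible $V$. Then
$0\leqslant\tilde f\leqslant1$, $\tilde f=1$ outside $B$, and
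\[
\int|\nabla\tilde f|^2+V\tilde f^2=\frac{1+o(1)}n,\qquad
\int|\nabla\tilde f|\leqslant C\Big(\frac{|B|}n\Big)^{1/2}.
\]
Let $F_k=\prod_{i<j\leqslant k}\tilde f(x_i-x_j)$, and let $Z_k$ be the integral of
$F_k^2$ against $k$ copies of the probability measure $\rho\,dx/m$. The union of
$N$ balls of radius $b$ has probability at most $2Kn|B|=o(1)$. Hence
$(1-o(1))Z_{k-1}\leqslant Z_k\leqslant Z_{k-1}$ for $k\leqslant N$.

Take $\psi$ proportional to $F_N\prod_j\phi(t,x_j)$. Expand $|\nabla_jF_N|^2$ into
terms which involve two or three particles. In each term, and in each potential
term, bound by $1$ the remaining factors $\tilde f$ which involve these particles.
Since $\rho$ is constant up to a factor $1+o(1)$ on balls of radius $b$, we get
\[
\mathcal K\leqslant(1+o(1))\frac{N^2}{2m^2n}\int\rho^2+CN\Big(n\int|\nabla\tilde f|\Big)^2
\leqslant\frac n2\int\rho^2+o(1)N .
\]
Integrating first in $x_1$, we also get
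\[
\Big\langle\sum_j\rho(x_j)\Big\rangle\geqslant N\frac{Z_{N-1}}{Z_N}\Big(\frac1m\int\rho^2-o(1)\Big)
\geqslant n\int\rho^2-o(1)N .
\]
Inserting both bounds into \eqref{eq:E} gives $\E\leqslant o(1)N$.

\section{Appendix II: Examples of Stationary Flows}

Write $x=(x_1,y)\in\R\times\R^2$. Let $I(y)$ be the average of $e^{\xi\cdot y}$
over the circle $|\xi|=1$, and put
\[
S(x)=3x_1+\log\big(\cosh x_1+I(y)\big).
\]
This is the logarithm of the Laplace transform of a measure whose support has
diameter $2$. So $v$ is the mean of the tilted probability measure, $\HS$ is its
covariance, and the higher derivatives of $S$ are its higher cumulants. It follows
that
\[
2\leqslant v_1\leqslant4,\qquad|(v_2,v_3)|\leqslant1,\qquad
-2\HS\leqslant\partial\HS\leqslant2\HS,\qquad|\nabla^kv|\leqslant C_k\sigma\quad(k\geqslant1).
\]
On the axis, $\HS(x_1,0)=(1+\cosh x_1)^{-1}\operatorname{diag}(1,\frac12,\frac12)$.
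Consequently
\begin{equation}
\HS\geqslant\tfrac14e^{-4|y|}\sigma\,\mathrm{Id},\qquad
\sigma\leqslant\frac{2e^{2|y|}}{1+\cosh x_1}.
\label{eq:ecc}
\end{equation}

Let $X_t$ be the flow of $v$. We claim that $\int_\R\sigma(X_t(x))\,dt\leqslant C$
for all $x$. Put $l=\log I$. Then $0\leqslant l\leqslant|y|$, $|\nabla l|\leqslant1$
and $\triangle l\leqslant C/(1+|y|)$. The weights of the two atoms and of the circle
in the tilted measure are proportional to $e^{\pm x_1}/2$ and $e^l$. Hence
\[
\sigma\leqslant Ce^{-||x_1|-l(y)|}+C\,\frac{\one_{|x_1|\leqslant l(y)}}{1+|y|}.
\]
Along a streamline $y$ moves radially outward, and both $x_1+l$ and $x_1-l$
increase at rate at least $1$. So the first term has a bounded integral. A
streamline which enters $\{|x_1|\leqslant l\}$ at $y=y_*$ leaves it for good after
a time at most $2|y_*|$. So the second term has a bounded integral too.

By the claim and Gronwall's inequality, all derivatives of $X_t$ of positive order
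are bounded uniformly in $t\in\R$. Let $y_-(x)$ be the limit of the $y$-component
of $X_t(x)$ as $t\to-\infty$. Its derivatives of positive order are bounded. Since
the axis is a streamline, $|y|\leqslant C|y_-(x)|$. For $\rho_*>0$ and large $M$,
define
\[
\rho(x)=\rho_*\exp\Big(-M\sqrt{1+|y_-(x)|^2}-\int_{-\infty}^0\sigma(X_t(x))\,dt\Big),\qquad
U=\frac{\triangle\sqrt\rho}{2\sqrt\rho}-\frac{|v|^2}2-\rho .
\]
Then $v\cdot\nabla\log\rho=-\sigma$, so $\dv(\rho v)=0$. Thus
$\phi=\sqrt\rho\,e^{iS}$ is a time independent solution of equation \eqref{eq:GP}
with a smooth bounded trap. For large $M$ we have $\rho\leqslant Ce^{-8|y|}$. By
\eqref{eq:ecc}, conditions \eqref{E1} and \eqref{E2} then hold for some $K$, and
$0<\int\rho\sigma<\infty$.

Define $\tau(x)$ by requiring that $X_{-\tau(x)}(x)$ lie in the plane $x_1=0$.
Since $2\leqslant v_1\leqslant4$, the derivatives of $\tau$ are bounded and
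$|x_1|\leqslant4|\tau|$. Hence $\phi$ is a stationary flow in the sense of
Definition \ref{def:stat}. Its truncations $\tilde\phi$ from Section
\ref{sec:main} are expanding flows of arbitrarily large mass. They satisfy
condition (b) of Theorem \ref{thm:main} with a fixed $K$, because
$\iint\tilde\rho\sigma\,dx\,dt\leqslant CL'\int\rho\sigma$.

On the axis the speed increases from $2$ to $4$, while the local speed of sound
$\sqrt\rho$ decreases. If $\rho_*$ is chosen so that the incoming density on the
axis lies between $4$ and $16$, the flow passes from subsonic to supersonic. The
incoming profile may be replaced by any positive function of $y_-$ which decays at
least as fast and whose logarithm has bounded derivatives of all positive orders.

\end{document}
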